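\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,mathrsfs,amsmath,amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\cD}{\overline{\mathbf D}}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
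\newcommand{\sL}{\mathscr L}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dv}{\mathrm{div}}

\title[Rationally connected varieties over the Nevanlinna class]{Rationally connected varieties\\ over the Nevanlinna class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Graber--Harris--Starr theorem holds over the field of meromorphic functions of bounded characteristic on the disc. Every rationally connected variety over this field has a Zariski dense set of rational points and satisfies weak approximation at the places of good reduction. As a consequence, a holomorphic disc of bounded characteristic lifts to a disc of bounded characteristic along any rationally connected fibration between smooth projective varieties, whatever its singular fibres. The proof combines the minimal model program with an extremal problem in Hardy space.
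\end{abstract}

\maketitle

\section{Introduction}

Over the function field of a complex curve, a rationally connected variety has rational points (Graber, Harris and Starr \cite{GHS}), and these satisfy weak approximation at the places of good reduction (Hassett and Tschinkel \cite{HT}). Benoist and Wittenberg~\cite{BW} brought the Euclidean topology into the subject. They asked whether the holomorphic sections of a rationally connected fibration over an open subset of a real or complex curve can be approximated by algebraic sections with prescribed jets. This \emph{tight approximation} property has recently been established by Wu \cite{Wu}. His proof builds on work of Gournay \cite{Gournay} and on the Oka principle of Du, Guo and Xie \cite{DGXOka} for smooth projective morphisms with rationally connected fibres.

These results are modelled on conjectures over number fields, but the fields they deal with have no archimedean places. Function theory provides a field which does. The \emph{Nevanlinna class} $\sN$ is the fraction field of the ring $H^\infty$ of bounded holomorphic functions on the unit disc $\bD$. In the dictionary between value distribution and Diophantine approximation \cite{Vojta}, the points of the disc are the finite places, the points of the circle are the archimedean ones, and the characteristic function is the height. If $Y$ is a complex projective variety with Fubini--Study form $\omega$, then $Y(\sN)$ is the set of holomorphic maps $f:\bD\to Y$ of \emph{bounded characteristic}, that is, such that
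$$\int_{\bD}\log(1/|z|)\,f^*\omega<\infty.$$

\begin{question}\label{q}
Does every rationally connected variety over $\sN$ have a rational point?
\end{question}

A variety over $\sN$ usually has infinitely many places of bad reduction. They may cluster arbitrarily tightly, and the discriminant may tend to $0$ exponentially fast near the circle. What is asked for is thus a bound on the height of a section that survives all these degenerations. No such bound follows from an Oka principle: there is a curve of genus~$1$ over $\sN$ that has a point with meromorphic coordinates on $\bD$ and no point over $\sN$ (Example~\ref{genus1}). We answer Question~\ref{q} in the affirmative.

\begin{thmintro}[Theorem~\ref{main}]\label{thmA}
If $X$ is a rationally connected variety over $\sN$, then $X(\sN)$ is Zariski dense in $X$.
\end{thmintro}

The same then holds for the functions of bounded characteristic on any domain with smooth boundary in a compact Riemann surface (Remark~\ref{bordered}). In geometric terms, Theorem~\ref{thmA} gives the following lifting property.

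\begin{thmintro}[Theorem~\ref{lifting}]\label{thmB}
Let $\pi:X\to Y$ be a surjective morphism of smooth projective complex varieties whose general fibre is rationally connected. Every holomorphic map $\bD\to Y$ of bounded characteristic lifts to a holomorphic map $\bD\to X$ of bounded characteristic.
\end{thmintro}

The theorem of Hassett and Tschinkel also carries over.

\begin{thmintro}[Theorem~\ref{weak}]\label{thmC}
Smooth projective rationally connected varieties over $\sN$ satisfy weak approximation at the points of $\bD$ where they have good reduction.
\end{thmintro}

Let us outline the proof of Theorem~\ref{thmA}. The minimal model program reduces it to the case of a Fano variety with terminal singularities. After approximating the coefficients by algebraic functions, we obtain sections over smaller discs from \cite{GHS} and \cite{HT}, with no control on their height. We then try to minimize the height. For a smooth Fano variety, the second variation at a minimum yields the required bound. This is a counterpart of Mori's bend-and-break \cite{Mori}. For a singular Fano variety it yields only an inequality of the form
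\begin{equation}\label{shape}
\text{height}\ \leq\ C\,(1+N+\mu),
\end{equation}
where $N$ counts the points at which the section meets the singular locus and $\mu$ measures how close its boundary values come to this locus. A priori, both terms are as large as the height.

The main work is to remove them. We control $\mu$ by modifying the section near its boundary, which is possible because the singular locus has codimension at least $2$ (Section~\ref{secboundary}). We cannot minimize $N$ directly, as it jumps upwards in limits. Instead we show that a suitable almost minimal section still satisfies the second variation inequality (Section~\ref{secvariation}). By \eqref{shape}, the infimum of $N$ is then approached by sections of bounded height. This compactness allows us to apply the maximum principle to the positions of the contact points, and to conclude that only those lying in bad fibres remain (Section~\ref{seccontact}).

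Several ingredients come from earlier work. Du, Guo and Xie \cite{DGXFano} used a second variation along a holomorphic frame that is unitary on the boundary to construct rational curves on smooth Fano manifolds. This is the closest precedent for \S\ref{subsecszego}. Beraldo \cite{Beraldo} proved Lang's conjecture on nonreal function fields over $\bR$ by a minimization argument. The boundary modification follows the method of Poletsky \cite{Poletsky} and of Bu and Schachermayer \cite{BS}. The finite-dimensional model of \S\ref{subsecmodel} is an analytic version of the one that Grinberg and Kazhdan \cite{GK} and Drinfeld \cite{Drinfeld} attach to an arc.

Our results stop short of a full analogue of tight approximation over $\sN$. We prove neither weak approximation at the places of bad reduction nor approximation in the Euclidean topology.

\subsection{Notation and conventions}\label{conventions}
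A variety over a field of characteristic $0$ is \emph{rationally connected} if it is geometrically integral and if a smooth projective model of it is rationally connected over an algebraic closure. A \emph{terminal Fano variety} is a normal, geometrically integral projective variety with terminal singularities and ample anticanonical class. Such a variety is rationally connected \cite{Zhang}.

We write $\bD_r$ for the open disc of radius $r$ centred at $0$, and $\int_r$ for the mean value on its boundary circle. Standard Hermitian norms on $\bC^m$ and on its tensor and exterior powers are denoted by $|\cdot|$. The norm of a vector-valued function in the Hardy space $H^2(\bD_r)$ is $\|x\|_r=(\int_r|x|^2)^{1/2}$.

We use the following classical facts (see \cite{Garnett}, \cite{Helson}). The Smirnov class $\sN^+$ of $\bD_r$ is the ring of quotients of bounded functions by bounded outer functions. It contains $H^2(\bD_r)$. Its nonzero elements are products of an inner and an outer function, and any family of inner functions has a greatest common divisor. A vector $f$ with entries in $\sN^+$ satisfies
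\begin{equation}\label{smirnov}
\log|f(0)|\leq\textstyle\int_\rho\log|f|\leq\int_r\log|f|\qquad(0<\rho<r).
\end{equation}
By the Beurling--Lax theorem, a closed subspace of $H^2(\bD_r)^m$ that is stable under multiplication by $z$ has the form $\Theta\cdot H^2(\bD_r)^l$, where $\Theta$ is an $m\times l$ matrix of bounded holomorphic functions whose boundary values are isometric almost everywhere.

\section{Families of Fano cones}\label{seccones}

In Sections \ref{seccones} to \ref{seccontact}, we fix a terminal Fano variety $X$ of dimension $n\geq1$ over $\sN$.

\subsection{The geometric data}
We spread out an affine cone over $X$ and list the properties that will be used.

\begin{prop}\label{data}
There exist a finitely generated $\bC$-subalgebra $A\subset H^\infty$ with spectrum $S$, a nonzero $\delta\in A$, an integral closed subscheme $Y\subset S\times\bA^{m+1}$ defined by homogeneous elements of $A[T_0,\dots,T_m]$, and a tuple $j=(j_i)$ of homogeneous polynomials of the same degree $k\geq1$ in this ring, with the following properties.

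The scheme $Y\otimes_A\sN$ is an affine cone over $X$. Let $S^0=\{\delta\neq0\}\subset S$ and $U=\{\delta j\neq0\}\subset Y$. Then $S^0$ is smooth and $U$ is smooth over $S^0$. For $s\in S^0$, the fibre $Y_s$ is irreducible of dimension $n+1$ and $Y_s\setminus U_s$ has codimension at least $2$ in it. Moreover:
\begin{enumerate}[(i)]
\item On $Y$, each $T_i$ satisfies a homogeneous monic equation over $A[T_0,\dots,T_n]$. There is a homogeneous $\Delta\in A[T_0,\dots,T_n]$, lying in the ideal $(j)$ of $\sO(Y)$, in which the coefficient of $T_0^{\deg\Delta}$ divides $\delta$.
\item There are polynomial vector fields $\xi_1,\dots,\xi_L$ along the fibres of $S\times\bA^{m+1}\to S$ that preserve the ideal of $Y$, have components in $(j)$, and span $T_{U/S^0}$.
\item There are integers $q,M\geq1$ and a homogeneous polynomial $\Xi$ over $A$, with values in $(\bigwedge^{n+1}\bC^{m+1})^{\otimes q}$, such that each $(\delta j_i)^M\Xi$ is an $\sO(Y)$-linear combination of tensor products of $q$ factors of the form $\xi_{l_0}\wedge\dots\wedge\xi_{l_n}$.
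\item For $s\in S^0$, there is $\beta>0$ such that $|j_*\Xi|/|j|^{q(n+1)-\beta}$ is bounded away from $0$ on the bounded subsets of $U_s$. Here $j_*$ is the map induced by the differential $dj$.
\item There is a proper morphism $\widetilde Y\to Y$, which is an isomorphism over $U$, such that $\widetilde Y$ is smooth over $S^0$ and $U_s$ is dense in $\widetilde Y_s$ for all $s\in S^0$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over $\sN$. Choose $q$ such that $-qK_X$ is Cartier and defines a projectively normal embedding $X\subset\bP^m$, and let $Y$ be the cone. Let $\pi:\widetilde X\to X$ be a resolution which is the blow-up of an ideal cosupported on the singular locus. Take for $j$ a basis of the sections of degree $k\gg0$ of this ideal. Then $j$ embeds $\widetilde X$ in a projective space. Its zero locus in $Y$ consists of the vertex and of the cone over the singular locus, so it has codimension at least $2$.

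Noether normalization gives (i). For (ii), multiply gener\-a\-tors of the module of derivations of $\sO(Y)$ by the $j_i$. For (v), resolve the singularities of $Y$.

A point $x\in U$ is a nonzero vector in the fibre of $\sO(-1)=\sO(qK_X)$ at $[x]$. Let $\upsilon(x)$ be the dual generator of $(\bigwedge^nT_{[x]}X)^{\otimes q}$. Taking exterior products with the Euler vector turns $\upsilon(x)$ into a generator $\Xi(x)$ of $(\bigwedge^{n+1}T_xY)^{\otimes q}$. The components of $\Xi$ are homogeneous regular functions on $U$, hence polynomials, as $Y$ is normal. Since the $\xi_l$ span $T_U$, we get (iii).

All these data are defined over a finitely generated subalgebra $A$ of $H^\infty$, once the $T_i$ for $i>n$, the $j_i$, the $\xi_l$, $\Delta$ and $\Xi$ have been multiplied by suitable nonzero scalars. We replace $Y$ with its closure in $S\times\bA^{m+1}$. If $\delta$ is divisible enough, the properties of $X$, $\widetilde X$ and $\widetilde Y$ hold in all fibres over $S^0$.

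It remains to check (iv), in such a fibre. Measure $\upsilon(x)$ with the K\"ahler metric that the embedding $j$ induces on $\widetilde X$. Then $|j_*\Xi(x)|$ is a constant multiple of $|j(x)|^{q(n+1)}|\upsilon(x)|$, and $|x||\upsilon(x)|$ depends only on $[x]$. Because $X$ is terminal, the divisor $K_{\widetilde X}-\pi^*K_X$ is effective and contains every component of the inverse image of the singular locus. Hence $|x||\upsilon(x)|\geq c\,(|x|^k/|j(x)|)^\beta$ for some $c>0$ and some $\beta\in(0,1/k]$. This implies (iv).
\end{proof}

For $(s,y)\in Y$ and $d\in\bC^L$, let $E(s,y,d)\in Y_s$ be the image of $y$ by the time-one flow of $\sum d_l\xi_l$. Let $\Omega$ be the set of $(s,y,d)$ such that $E(s,y,ud)$ is defined for all $u\in\cD$. It is an open neighbourhood of $Y\times\{0\}$ in $Y\times\bC^L$, on which $E$ is holomorphic. As the $\xi_l$ preserve the ideal $(j)$, the vector $j$ satisfies a linear differential equation along the flow. Thus
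\begin{equation}\label{flow}
j(s,E(s,y,d))=\Gamma(s,y,d)\,j(s,y)
\end{equation}
for an invertible matrix $\Gamma$ of holomorphic functions on $\Omega$.

\subsection{Lifts}
Fix a compact subset $K\subset S(\bC)$ and a point $s_0\in K\cap S^0$. Until the end of Section~\ref{seccontact}, we let $b:\bD\to S(\bC)$ be any holomorphic map with $b(\bD)\subset K$ and $b(0)=s_0$. \emph{The letter $C$ denotes positive constants that depend only on the data of Proposition~\ref{data}, on $K$ and on $s_0$.} In particular, they do not depend on $b$ or on any radius.

\begin{defn}
A \emph{lift} over an open disc $D\subset\bD$ centred at $0$ is a holomorphic map $x:D\to\bC^{m+1}$ such that $x(z)\in Y_{b(z)}$ for all $z\in D$ and $x(0)\in U_{s_0}$. A lift over a closed disc is a lift over some larger open disc.
\end{defn}

If $f$ is a polynomial over $A$, we write $f(x)$ for the function $z\mapsto f(b(z),x(z))$. The \emph{contact divisor} of a lift $x$ is the divisor of common zeros of the $j_i(x)$. It does not contain $0$. For $0<\rho<1$, put
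$$w_\rho(z)=\log(\rho/|z|)+\rho^2-|z|^2\ \text{ if }|z|<\rho,\qquad w_\rho(z)=0\ \text{ otherwise.}$$
This weight increases with $\rho$. On $\bD_\rho\setminus\{0\}$, it is strictly superharmonic and lies between $\log(\rho/|z|)$ and $3\log(\rho/|z|)$. For an effective divisor $Q=\sum a_z[z]$, we set $N_\rho(Q)=\sum a_zw_\rho(z)$. The three quantities in \eqref{shape} are
$$h(x)=-\log|j(x)(0)|,\qquad N_\rho(x)=N_\rho(\text{contact divisor of }x),\qquad \mu_\rho(x)=-\textstyle\int_\rho\log|j(x)|.$$
Since $|j(x)|\leq C|x|^k$, we have
\begin{equation}\label{lower}
h(x)\geq\mu_\rho(x)\geq-k\log\|x\|_\rho-C.
\end{equation}

The next three sections prove the following uniform estimate.

\begin{thm}\label{uniform}
If $b$ has a lift over $\bD$, then for every $\rho<1$ it has a lift $x$ over $\cD_\rho$ such that $\|x\|_\rho\leq C$ and $h(x)\leq C$.
\end{thm}

\section{Moving the boundary away from the singular locus}\label{secboundary}

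A lift $x$ over $\cD_\rho$ has \emph{boundary in $U$} if $\delta(b)j(x)$ does not vanish on $\partial\bD_\rho$. In this section we show that $\mu_\rho$ can be bounded without affecting $h$ or $N_\rho$.

\begin{prop}\label{boundary}
Let $x$ be a lift over $\cD_\rho$ with boundary in $U$. There is a lift $x'$ over $\cD_\rho$, with the same value at $0$ and the same contact divisor on $\cD_\rho$, such that $\|x'\|_\rho^2+\mu_\rho(x')\leq C(\|x\|_\rho^2+1)$.
\end{prop}

For an upper semicontinuous function $\varphi:U\to[-\infty,\infty)$, define
$$\varphi'(s,y)=\inf_d\int_0^1\varphi\big(s,E(s,y,e^{2\pi it}d)\big)\,dt,$$
the infimum being taken over the $d$ with $(s,y,d)\in\Omega$. This makes sense by \eqref{flow}. The function $\varphi'$ is upper semicontinuous and $\varphi'\leq\varphi$.

\begin{lem}\label{onestep}
Let $x$ be a lift over $\cD_\rho$ with boundary in $U$, and let $a>\int_\rho\varphi'(b,x)$. There is a lift $x'$ over $\cD_\rho$ with boundary in $U$, with the same value at $0$ and the same contact divisor on $\cD_\rho$, such that $\int_\rho\varphi(b,x')<a$.
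\end{lem}

\begin{proof}
If continuous functions $\varphi_\nu$ decrease to $\varphi$, the $\varphi'_\nu$ decrease to $\varphi'$. We may therefore assume that $\varphi$ is continuous. Choose a continuous function $\chi>\varphi'(b,x)$ on $\partial\bD_\rho$ with $\int_\rho\chi<a$. We can cut the circle into finitely many closed arcs, on each of which a constant $d$ makes the integral defining $\varphi'(b,x)$ smaller than $\chi$. Multiply these constants by cut-off functions near the endpoints of the arcs. Since $\varphi$ is bounded on the compact subsets of $U$, we obtain a continuous map $d:\partial\bD_\rho\to\bC^L$ with $(b,x,d)\in\Omega$ and
\begin{equation}\label{double}
\int_\rho\int_0^1\varphi\big(b,E(b,x,e^{2\pi it}d)\big)\,dt<a.
\end{equation}
Both conditions are open, so we may take $d$ to be a Laurent polynomial.

Set $x_\nu(z)=E(b(z),x(z),(z/\rho)^\nu d(z))$. For large $\nu$ this is defined on all of $\cD_\rho$. Indeed $(b,x,d)\in\Omega$ near the circle, and $(z/\rho)^\nu d(z)$ tends to $0$ uniformly away from it. Thus $x_\nu$ is a lift with $x_\nu(0)=x(0)$. By \eqref{flow}, it has boundary in $U$ and the same contact divisor as $x$. Finally, the curves $z\mapsto(z,(z/\rho)^\nu)$ become equidistributed in $\partial\bD_\rho\times\partial\bD$, so $\int_\rho\varphi(b,x_\nu)$ tends to the left-hand side of \eqref{double}.
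\end{proof}

\begin{proof}[Proof of Proposition~\ref{boundary}]
Put $\varphi_0(s,y)=|y|^2-\log|j(s,y)|$ and $\varphi_{l+1}=\varphi_l'$. Let $\varphi_\infty$ be the decreasing limit of the $\varphi_l$. We claim that
\begin{equation}\label{envelope}
\varphi_\infty(s,y)\leq C(|y|^2+1)-\log|\delta(s)|\qquad(s\in K\cap S^0,\ y\in U_s).
\end{equation}
Since $\int_\rho\log|\delta(b)|\geq\log|\delta(s_0)|$, the claim implies that $\int_\rho\varphi_l(b,x)<C(\|x\|_\rho^2+1)$ for some $l$. Applying Lemma~\ref{onestep} $l$ times then proves the proposition.

Fix $s$. By monotone convergence, $\varphi_\infty$ satisfies the sub-mean value inequality on all the discs $u\mapsto E(s,y,ud)$. These discs point in every tangent direction at $y$. Hence any $C^2$ function touching $\varphi_\infty$ from above has a semipositive complex Hessian at the point of contact. In other words, $\varphi_\infty$ is plurisubharmonic on $U_s$, or identically $-\infty$ (see \cite[\S1]{EGZ}).

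Let $p:Y_s\to\bC^{n+1}$ be the projection to the first $n+1$ coordinates. By Proposition~\ref{data}~(i), it is finite and $|y|\leq C|p(y)|$. The function $\Phi(v)=\max_{p^{-1}(v)}\varphi_\infty$ is plurisubharmonic outside $p(Y_s\setminus U_s)$. This set has codimension at least $2$, so $\Phi$ extends to a plurisubharmonic function on $\bC^{n+1}$. The inequality $\varphi_\infty\leq\Phi\circ p$ holds almost everywhere on $U_s$, hence everywhere. From $\varphi_\infty\leq\varphi_0$ and $\Delta\in(j)$, we get
$$\Phi(v)\leq C(|v|^2+1)-\log|\Delta(s,v)|.$$
On the circle $\{v+(u,0,\dots,0):|u|=1\}$, the mean of $\log|\Delta|$ is at least the logarithm of the modulus of the leading coefficient of $\Delta$ in $T_0$. It is thus at least $\log|\delta(s)|-C$. The sub-mean value inequality for $\Phi$ on this circle gives \eqref{envelope}.
\end{proof}

\section{The second variation}\label{secvariation}

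The goal of this section is to bound the height in terms of the contact divisor alone.

\begin{prop}\label{heightcontact}
Let $x_0$ be a lift over $\cD_\sigma$, where $\sigma<1$, and let $\varepsilon\in(0,1)$. There is a lift $x$ over $\cD_\sigma$ such that
$$N_\sigma(x)\leq N_\sigma(x_0)+\varepsilon,\qquad\|x\|_\sigma\leq C,\qquad h(x)\leq C(1+N_\sigma(x_0)).$$
\end{prop}

\subsection{Almost minimal lifts}
Let $\psi:\bR\to\bR$ be a primitive of $\frac32-\frac1\pi\arctan t$, so that $1\leq\psi'\leq2$ and $\psi''(t)=-1/(\pi(1+t^2))$. Fix $0<\rho<r<1$ and $\Lambda\geq1$. Let $\sL$ be the set of lifts over $\bD_r$ with entries in $H^2(\bD_r)$, and assume that it is nonempty. For $x\in\sL$, set
\begin{equation}\label{defF}
\sF(x)=\|x\|_r^2+\psi(h(x))+\Lambda N_\rho(x)+\mu_\rho(x).
\end{equation}
By \eqref{lower}, the functional $\sF$ is bounded below, and $\|x\|_r$ and $h(x)$ are bounded on its sublevel sets. Moreover $\sF(x/2)\leq\sF(x)-\frac34\|x\|_r^2+3k\log2$, so that
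\begin{equation}\label{scaling}
\sF(x)\leq\inf\sF+1\quad\Longrightarrow\quad\|x\|_r\leq C.
\end{equation}

The infimum need not be attained, because $N_\rho$ is not lower semicontinuous. The next lemma provides a substitute for a minimum. By a \emph{variation} of $x\in\sL$, we mean a holomorphic map $u\mapsto x_u\in H^2(\bD_r)^{m+1}$, defined near $0\in\bC$ and with value $x$ at $0$, such that the $x_u$ are lifts with the same contact divisor as $x$.

\begin{lem}\label{almostmin}
There is $x\in\sL$ with $\sF(x)\leq\inf\sF+1$ such that the derivative $v$ at $u=0$ of any variation of $x$ satisfies
\begin{equation}\label{levi}
|dj(v(0))|^2\leq8\pi\,(1+h(x)^2)\,e^{-2h(x)}\,\|v\|_r^2,
\end{equation}
where $dj$ is the differential of $j(s_0,\cdot)$ at $x(0)$.
\end{lem}

\begin{proof}
Take a minimizing sequence $(x_\nu)$. After extraction, it converges locally uniformly to some $x_\infty\in\sL$. Choose $i$ and $\rho<\rho'<\rho''<r$ such that $j_i(x_\infty)$ has no zero on $\partial\bD_{\rho'}$. Let $e$ be its number of zeros in $\bD_{\rho'}$. If $\kappa\in(0,1)$ is small, then for $\|x-x_\infty\|_{\rho''}\leq\kappa$ the function $j_i(x)$ stays away from $0$ on $\partial\bD_{\rho'}$ and has $e$ zeros in $\bD_{\rho'}$. Let $P_x$ be the monic polynomial with these zeros. Consider the linear map
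$$B(x):\textstyle\bigoplus_{i'}\bC[z]/(P_x)\longrightarrow\bC[z]/(P_x)$$
given by multiplication by the $j_{i'}(x)$. Its corank is the degree of the contact divisor of $x$ on $\bD_{\rho'}$. Its matrix in the monomial bases is computed by Cauchy integrals on $\partial\bD_{\rho'}$. Hence it is bounded, continuous for locally uniform convergence, and holomorphic along variations.

After a further extraction, the $B(x_\nu)$ all have the same rank $e'$, and one minor $\mathcal R$ of size $e'$ is nonzero at all the $x_\nu$. We rescale it so that $|\mathcal R|\leq1$. Let $\sL'$ be the set of $x\in\sL$ such that $\|x-x_\infty\|_{\rho''}\leq\kappa$, $\mathrm{rk}\,B(x)\leq e'$ and $\mathcal R(x)\neq0$. On $\sL'$ the contact divisor on $\bD_{\rho'}$ has constant degree, so it varies continuously, and $N_\rho$ is continuous. Put
$$\sF'(x)=\sF(x)+\|x-x_\infty\|_{\rho''}^2-\eta\log|\mathcal R(x)|.$$
Choosing first $\nu$ large and then $\eta>0$ small, we ensure that $\sF'(x_\nu)<\inf\sF+\kappa^2$. A minimizing sequence for $\sF'$ on $\sL'$ has a subsequence converging locally uniformly to a lift at which $\mathcal R\neq0$, that is, to an element of $\sL'$. The terms $\|\cdot\|_r$ and $\mu_\rho$ are lower semicontinuous. So $\sF'$ attains its minimum on $\sL'$, at a lift $x$ with $\sF(x)\leq\inf\sF+1$ and $\|x-x_\infty\|_{\rho''}<\kappa$.

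Any variation $x_u$ of $x$ stays in $\sL'$ for small $u$. As functions of $u$, the term $N_\rho(x_u)$ is constant, $\log|\mathcal R(x_u)|$ is harmonic and $\mu_\rho(x_u)$ is superharmonic. The sum of the three other terms of $\sF'$ must therefore have a nonnegative Laplacian at $u=0$. Thus
$$2\|v\|_r^2+\partial_u\bar\partial_u\,\psi(h(x_u))|_{u=0}\geq0.$$
Write $dj(v(0))/|j(x)(0)|=v'+v''$, with $v'$ parallel to $j(x)(0)$ and $v''$ orthogonal to it. The last term equals $\frac14\psi''(h(x))|v'|^2-\frac12\psi'(h(x))|v''|^2$, and \eqref{levi} follows.
\end{proof}

\subsection{A determinant inequality}\label{subsecszego}
The positivity of the anticanonical class enters through the following lemma.

\begin{lem}\label{szego}
The lift $x$ of Lemma~\ref{almostmin} satisfies $h(x)\leq C\big(1+N_\rho(x)+\max(\mu_\rho(x),0)\big)$.
\end{lem}

\begin{proof}
Recall from \eqref{scaling} that $\|x\|_r\leq C$. Let $\theta$ be the greatest common inner divisor of the $j_i(x)$ on $\bD_r$. By \eqref{smirnov}, we have $\int_\rho\log|j(x)/\theta|\leq\int_r\log|j(x)|\leq C$. By Jensen's formula, $\int_\rho\log|\theta|\leq\log|\theta(0)|+N_\rho(x)$. Therefore
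\begin{equation}\label{inner}
-\log|\theta(0)|\leq N_\rho(x)+\mu_\rho(x)+C.
\end{equation}

Let $o$ be a bounded outer function on $\bD_r$ such that $y=ox$ is bounded. For $d\in H^\infty(\bD_r)^L$ and small $u$, set $x_u=o^{-1}E(b,y,u\,o\,d)$. Then $x_u-x$ is a convergent power series in $u$ with coefficients in $H^\infty(\bD_r)^{m+1}$. Since the fibres of $Y$ are cones, \eqref{flow} shows that $x_u$ is a variation of $x$. Its derivative is $\sum d_l\xi_l(y)$.

By continuity, \eqref{levi} holds for all $v$ in the closure of these derivatives in $H^2(\bD_r)^{m+1}$. By the Beurling--Lax theorem, this closure is $\Theta\cdot H^2(\bD_r)^{n+1}$, for a bounded matrix $\Theta$ with isometric boundary values. The number of columns is $n+1$ because they form a basis of the tangent space of $U_{b(z)}$ at $y(z)$ for general $z$. Apply \eqref{levi} to the columns of $\Theta$, and let $\Omega_\Theta$ be the $q$-th tensor power of their exterior product. Writing $h=h(x)$, we obtain
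\begin{equation}\label{det}
|j_*\Omega_\Theta(0)|\leq C\,(1+h^2)^{q(n+1)/2}\,e^{-q(n+1)h}.
\end{equation}

Each $\xi_l(y)$ equals $\Theta c_l$ for some $c_l\in H^2(\bD_r)^{n+1}$, and $c_l$ is bounded as $\Theta$ is isometric on the circle. By Proposition~\ref{data}~(iii) and homogeneity, it follows that $\Xi(x)=\gamma\,\Omega_\Theta$, where $\gamma$ is a meromorphic function such that $(\delta(b)j_i(x))^M\gamma\in\sN^+$ for all $i$. Hence $(\delta(b)\theta)^M\gamma\in\sN^+$. On the circle, $|\gamma|=|\Xi(x)|\leq C|x|^{\deg\Xi}$. So \eqref{smirnov} gives $|\gamma(0)|\leq C|\theta(0)|^{-M}$.

On the other hand, $|x(0)|\leq C$, and Proposition~\ref{data}~(iv) shows that $|j_*\Xi(x(0))|\geq C^{-1}e^{(\beta-q(n+1))h}$. Comparing with \eqref{det}, we find
$$e^{\beta h}\leq C\,(1+h^2)^{q(n+1)/2}\,|\theta(0)|^{-M}.$$
Together with \eqref{inner}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{heightcontact}}
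For $\Lambda\geq1$, consider the functional without proximity term
$$\sG_\rho(x)=\|x\|_\rho^2+\psi(h(x))+\Lambda N_\rho(x).$$
Let $I$ be the infimum of $\sG_\sigma$ on the lifts over $\cD_\sigma$. It is finite by \eqref{lower}. Choose $x_1$ with $\sG_\sigma(x_1)<I+1$. As in \eqref{scaling}, we have $\|x_1\|_\sigma\leq C$. Next, choose $\rho>\sigma$ close to $\sigma$ such that $x_1$ is a lift over $\cD_\rho$ with boundary in $U$, with $\sG_\rho(x_1)<I+1$ and $\|x_1\|_\rho\leq C$.

Proposition~\ref{boundary} provides a lift $x_2$ over $\cD_\rho$ with $\sG_\rho(x_2)+\mu_\rho(x_2)\leq I+C$. For $r>\rho$ close enough to $\rho$, the functional \eqref{defF} thus satisfies $\inf\sF\leq\sF(x_2)\leq I+C$. Let $x$ be the lift given by Lemma~\ref{almostmin}. Then $\|x\|_\sigma\leq\|x\|_r\leq C$, and
$$I+\mu_\rho(x)\leq\sG_\sigma(x)+\mu_\rho(x)\leq\sF(x)\leq I+C.$$
Hence $\mu_\rho(x)\leq C$, \emph{whatever the value of $\Lambda$}. In view of \eqref{lower}, we also have
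$$\Lambda N_\rho(x)\leq I+C\leq\Lambda N_\sigma(x_0)+\|x_0\|_\sigma^2+\psi(h(x_0))+C.$$
If $\Lambda$ was chosen large enough, we get $N_\sigma(x)\leq N_\rho(x)\leq N_\sigma(x_0)+\varepsilon$. Lemma~\ref{szego} now gives the bound on $h(x)$.\qed

\section{Moving the contact points}\label{seccontact}

It remains to find lifts for which $N_\rho$ is bounded.

\subsection{A local lemma}
At a given point, a germ can be moved off the singular locus, up to an order controlled by $\delta$. This is a quantitative form of Kolchin's irreducibility theorem for arc spaces.

\begin{lem}\label{kolchin}
There is an integer $M'$, depending only on the data of Proposition~\ref{data}, with the following property. Let $y$ be a holomorphic germ at $z_0\in\bD$ with $y(z)\in Y_{b(z)}$ and $j(y)\not\equiv0$. Then $y$ belongs to a holomorphic family of such germs $y_u$, with $y_0=y$, such that $\ord_{z_0}j(y_u)\leq M'\ord_{z_0}\delta(b)$ for some $u$ arbitrarily close to $0$.
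\end{lem}

\begin{proof}
Cover $\widetilde Y$ by finitely many affine open subsets. By properness, the germ $(b,y)$ lifts to a germ $\tilde y$ with values in one of them, say $W$. Let $\partial_1,\dots,\partial_l$ generate the module of $A$-linear derivations of $\sO(W)$. The Taylor coefficients in $u\in\bC^l$ of $j\circ\exp(\sum u_i\partial_i)$ are regular functions on $W$. By Proposition~\ref{data}~(v), they have no common zero over $S^0$. So the ideal they generate contains $\delta^{M'}$, for some $M'$ that we may choose independent of $W$.

Let $y_u$ be the image in $Y$ of $\exp(\sum u_i\partial_i)(\tilde y)$. If $j(y_u)$ vanished to order greater than $M'\ord_{z_0}\delta(b)$ for all small $u$, so would all these Taylor coefficients along $\tilde y$. Then so would $\delta(b)^{M'}$, which is absurd.
\end{proof}

\subsection{The maximum principle}\label{subsecmodel}

\begin{prop}\label{fewcontacts}
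Let $\rho<\sigma<1$. If $b$ has a lift over $\cD_\sigma$, it has one such that $N_\rho\leq C$.
\end{prop}

\begin{proof}
Let $N_0$ be the infimum of $N_\sigma$ on the lifts over $\cD_\sigma$. By Proposition~\ref{heightcontact}, there are lifts $x_\nu$ over $\cD_\sigma$ with $N_\sigma(x_\nu)\to N_0$ and with $\|x_\nu\|_\sigma$ and $h(x_\nu)$ bounded. Divide $x_\nu$ by the outer function on $\bD_\sigma$ with boundary modulus $(1+|x_\nu|^2)^{1/2}$, which extends across the circle. We may thus assume that $|x_\nu|\leq1$ on $\cD_\sigma$, with $h(x_\nu)$ still bounded. After extraction, the $x_\nu$ converge locally uniformly to a lift $x$ over $\bD_\sigma$, and their contact divisors converge to an effective divisor $Q$ on $\bD_\sigma$. We shall prove that
\begin{equation}\label{goal}
Q\leq M'\,\dv(\delta(b)).
\end{equation}
This suffices, since $N_\rho(x_\nu)\to N_\rho(Q)$ and since $N_\rho(\dv(\delta(b)))\leq C$ by Jensen's formula.

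Let $z_0$ be a point of $Q$, of multiplicity $a\geq1$. Choose $m-n$ equations $f$ of $Y$ that define $Y$ near $(s_0,x(0))$. Let $g\in(j)$ be a multiple of a maximal minor of their Jacobian matrix $Df$, with $g(x)(0)\neq0$. There is a polynomial matrix $H$ with $Df\cdot H=g\cdot\mathrm{Id}$. Put $e=\ord_{z_0}g(x)$. Let $V\subset\bD_\sigma\setminus\{0\}$ be a closed disc centred at $z_0$ on which $g(x)$ has no other zero.

Let $Z$ be the set of pairs $\zeta=(P,\bar y)$, where $P$ is a monic polynomial of degree $e$ with roots in the interior of $V$ and $\bar y$ is a vector of polynomials of degree less than $3e$, such that
$$P\mid g(\bar y)\quad\text{and}\quad P^3\mid f(\bar y)\quad\text{on }V.$$
This is a finite-dimensional analytic set. Let $R(\zeta)$ be the divisor of common zeros of $P$ and $j(\bar y)$. As in the proof of Lemma~\ref{almostmin}, its degree is the corank of a matrix depending holomorphically on $\zeta$. For large $\nu$, let $P_\nu$ be the monic polynomial whose roots are the zeros of $g(x_\nu)$ in $V$. The points $\zeta_\nu=(P_\nu,x_\nu\bmod P_\nu^3)$ of $Z$ converge to the point $\zeta_\infty$ defined in the same way by $x$. As $g\in(j)$, the divisor $R(\zeta_\nu)$ is the part of the contact divisor of $x_\nu$ that lies in $V$. It has degree $a$.

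\begin{Step}\label{step1}
\emph{For all $\zeta$ in a neighbourhood of $\zeta_\infty$ in $Z$, one has $N_\sigma(R(\zeta))\geq a\,w_\sigma(z_0)$.}
\end{Step}

We graft $\zeta=(P,\bar y)$ onto $x_\nu$. Call a function \emph{small} if it is holomorphic near $\cD_\sigma$ and if its supremum on $\cD_\sigma$ tends to $0$ as $(\zeta,\nu)\to(\zeta_\infty,\infty)$. If a small function is divisible by $P^l$, the quotient is small, by the maximum principle on $V$.

The functions $G=g(x_\nu)/P_\nu$ are uniformly bounded on $\cD_\sigma$ and uniformly bounded away from $0$ on $V$. By Hermite interpolation, there is a small polynomial vector $c$ such that $y=x_\nu+G^3c$ is congruent to $\bar y$ modulo $P^3$. Then $g(y)=G\cdot(P+\text{small})$ is divisible by $P$, and $f(y)=G^3\cdot\text{small}$ is divisible by $P^3$. Hence
$$g(y)=GP\cdot(1+\text{small}),\qquad f(y)=g(y)^3\cdot\text{small}.$$
We now apply Newton's method in Tougeron's form. Taylor's formula gives
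$$f\big(y+g(y)^2H(y)t\big)=f(y)+g(y)^3t+g(y)^4F(t),$$
where $F$ is a polynomial in $t$ with uniformly bounded holomorphic coefficients and no terms of degree less than $2$. By the implicit function theorem, the equation $t+g(y)F(t)=-f(y)/g(y)^3$ has a small solution $t$. Then $x'=y+g(y)^2H(y)t$ satisfies $f(x')=0$. Near $z=0$ the map $x'$ is close to $x$, so $(b,x')$ takes values in $Y$ there, and hence everywhere. Thus $x'$ is a lift over $\cD_\sigma$.

The function $g(x')$ is $GP$ times a unit, and we have $x'\equiv x_\nu$ modulo $G$ and $x'\equiv\bar y$ modulo $P$. Since $g\in(j)$, the contact divisor of $x'$ agrees with that of $x_\nu$ outside $V$ and with $R(\zeta)$ on $V$. So
$$N_0\leq N_\sigma(x')=N_\sigma(x_\nu)-N_\sigma(R(\zeta_\nu))+N_\sigma(R(\zeta)).$$
Letting $\nu\to\infty$ completes Step~\ref{step1}.

\begin{Step}\label{step2}
\emph{Near $\zeta_\infty$, one has $\deg R(\zeta)\geq a$, and equality implies $R(\zeta)=a[z_0]$.}
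\end{Step}

The inequality follows from Step~\ref{step1}, as the support of $R(\zeta)$ is close to $z_0$. By upper semicontinuity of the degree, a point at which equality holds lies on an irreducible component $Z'$ of the germ $(Z,\zeta_\infty)$ along which $\deg R=a$ outside a nowhere dense analytic subset. Outside this subset, the monic polynomial with divisor $R(\zeta)$ has bounded holomorphic coefficients. They extend to the normalization of $Z'$, and at the point above $\zeta_\infty$ they define $(z-z_0)^a$.

The sum of the values of $w_\sigma$ at the roots of this polynomial is plurisuperharmonic. By Step~\ref{step1}, it attains its minimum at the point above $\zeta_\infty$. It is therefore constant. On a dense open subset, the roots are locally holomorphic functions. Since $w_\sigma$ is \emph{strictly} superharmonic, these functions are constant. So the polynomial is identically $(z-z_0)^a$, which proves Step~\ref{step2}.

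\begin{Step}
\emph{One has $a\leq M'\ord_{z_0}\delta(b)$.}
\end{Step}

Fix a large $\nu$. By semicontinuity and Step~\ref{step2}, we have $R(\zeta)=a[z_0]$ for all $\zeta\in Z$ close to $\zeta_\nu$. Deform the germ of $x_\nu$ at $z_0$ into germs $y_u$ as in Lemma~\ref{kolchin}, and let $y_u=x_\nu$ near the other roots of $P_\nu$. Let $P_u$ be the monic polynomial formed with the zeros of $g(y_u)$ near the roots of $P_\nu$. Then $(P_u,y_u\bmod P_u^3)$ is a point of $Z$ that tends to $\zeta_\nu$ as $u\to0$. Hence $\ord_{z_0}j(y_u)=a$ for all small $u$. Lemma~\ref{kolchin} gives the required bound, and \eqref{goal} is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
By Proposition~\ref{fewcontacts}, there is a lift $x_0$ over $\cD_\rho$ with $N_\rho(x_0)\leq C$. Apply Proposition~\ref{heightcontact} to it, with $\sigma=\rho$.
\end{proof}

\section{Rational points}\label{secpoints}

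\subsection{Fano varieties}

\begin{prop}\label{fano}
A terminal Fano variety $X$ over $\sN$ has a smooth $\sN$-point.
\end{prop}

\begin{proof}
We may assume that $\dim X\geq1$, and we use the data of Proposition~\ref{data}. The inclusion $A\subset H^\infty$ defines a holomorphic map $b:\bD\to S(\bC)$ with relatively compact image. Let $K$ be a compact neighbourhood of the closure of this image. After applying an automorphism of $\bD$, we may assume that $s_0=b(0)$ lies in $S^0$.

Fix $r<1$. The theorem of Demailly, Lempert and Shiffman \cite[Theorem~1.1]{DLS} states that a holomorphic map from $\bD$ to a smooth quasi-projective variety is a uniform limit on $\bD_r$ of Nash algebraic maps with the same value at $0$. Apply it to the lift of $b$ to a resolution of $S$. We obtain holomorphic maps $b':\bD_r\to K$ with $b'(0)=s_0$, arbitrarily close to $b$, whose coordinates are algebraic over $\bC(z)$.

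Together with $z$, these coordinates generate the function field $F$ of a complex curve. Pulling back the family $\widetilde X$ by $b'$ gives a smooth projective rationally connected variety over $F$ with good reduction at the place defined by $0\in\bD_r$. By \cite{GHS} and \cite{HT}, it has an $F$-point that specializes at this place to a point of the image of $U_{s_0}$. Choose homogeneous coordinates for this point that are holomorphic on $\bD_r$ and have no common zero. They form a lift over $\bD$ of the map $z\mapsto b'(rz)$, to which Theorem~\ref{uniform} therefore applies.

Letting $r\to1$, we find maps $b_\nu\to b$, radii $\rho_\nu\to1$, and lifts $x_\nu$ of $b_\nu$ over $\cD_{\rho_\nu}$ with $\|x_\nu\|_{\rho_\nu}\leq C$ and $h(x_\nu)\leq C$. A subsequence converges locally uniformly to a lift $x$ of $b$ over $\bD$ whose entries lie in $H^2(\bD)\subset\sN$. As $j(x)\not\equiv0$, it defines a smooth $\sN$-point of $X$.
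\end{proof}

\subsection{Rationally connected varieties}
For $a\in\bD$, let $\sN_a=\bC((z-a))$ be the completion of $\sN$ at $a$. The next lemma says in particular that $\sN$ is a large field in the sense of Pop \cite{Pop}.

\begin{lem}\label{large}
Let $V$ be a smooth irreducible variety over $\sN$, let $p\in V(\sN)$ and let $\Sigma\subset\bD$ be finite. The $\sN$-points that lie in any given neighbourhood of $p$ in $\prod_{a\in\Sigma}V(\sN_a)$ are Zariski dense in $V$.
\end{lem}

\begin{proof}
We may assume that $V$ is closed in an affine space and that $p$ is the origin. Choose polynomial vector fields $\partial_1,\dots,\partial_l$ with coefficients in $H^\infty$ that are tangent to $V$ and span $T_pV$. Multiply them by a high power $\Pi$ of $\prod_{a\in\Sigma}(z-a)$. For small $u\in\bC^l$, the flow $p_u(z)=\exp(\sum u_i\partial_i(z))(0)$ is defined for all $z\in\bD$. It is bounded, holomorphic in $(z,u)$ and divisible by $\Pi$. Thus $p_u$ is an $\sN$-point of $V$ in the given neighbourhood. If a polynomial vanishes at all the $p_u$, differentiating in $u$ shows that it vanishes on $V$ to infinite order at $p$, hence identically.
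\end{proof}

\begin{thm}\label{main}
The rational points of a rationally connected variety $X$ over $\sN$ are Zariski dense.
\end{thm}

\begin{proof}
We argue by induction on $\dim X$, the case of dimension $0$ being trivial. The statement is birational. By the minimal model program (\cite{BCHM}, and \cite{LM} for ground fields of characteristic $0$ that are not algebraically closed), we may assume that $X$ is projective with terminal singularities and carries a Mori fibration $X\to X'$. Here $\dim X'<\dim X$, and the fibres over a dense open subset of $X'$ are terminal Fano varieties. The variety $X'$ is rationally connected, so $X'(\sN)$ is dense. By Proposition~\ref{fano} and Lemma~\ref{large}, the fibre over a general point of $X'(\sN)$ has a dense set of rational points.
\end{proof}

\begin{rmk}\label{bordered}
Weil restriction preserves rational connectedness, so Theorem~\ref{main} holds over any finite extension of $\sN$. This covers the field of functions of bounded characteristic on a connected domain with nonempty smooth boundary in a compact Riemann surface, since such a domain is a finite ramified covering of $\bD$ \cite{Ahlfors}.
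\end{rmk}

\begin{thm}\label{lifting}
Let $\pi:X\to Y$ be a surjective morphism of smooth projective complex varieties whose general fibre is rationally connected. Then $X(\sN)\to Y(\sN)$ is onto.
\end{thm}

\begin{proof}
Let $y\in Y$ be the image of a morphism $\Spec(\sN)\to Y$. By a theorem of Hogadi and Xu \cite{HX}, the fibre $\pi^{-1}(y)$ contains a rationally connected subvariety defined over the residue field of $y$. Extend scalars to $\sN$ and apply Theorem~\ref{main}.
\end{proof}

\subsection{Weak approximation}
A smooth projective variety over $\sN$ has \emph{good reduction} at $a\in\bD$ if it has a smooth projective model over $\bC[[z-a]]$. Given Theorem~\ref{main}, weak approximation at these places follows from Koll\'ar's method of smoothing combs over large fields \cite{KollarLocal}.

\begin{thm}\label{weak}
Let $X$ be a smooth projective rationally connected variety over $\sN$, and let $\Sigma\subset\bD$ be a finite set of points of good reduction. Then $X(\sN)$ is dense in $\prod_{a\in\Sigma}X(\sN_a)$.
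\end{thm}

\begin{proof}
Choose $p\in X(\sN)$ by Theorem~\ref{main}, and let $p_a\in X(\sN_a)$ be given for $a\in\Sigma$. The special fibre at $a$ is rationally connected, so the reductions of $p$ and $p_a$ lie on a very free rational curve \cite[IV.3]{KollarBook}. By Hensel's lemma, it lifts to a very free curve $f_a:\bP^1\to X$ over $\sN_a$ with $f_a(0)=p$ and $f_a(\infty)=p_a$. The very free curves sending $0$ to $p$ form a smooth $\sN$-scheme. After moving $f_a$ and $p_a$ slightly, we may therefore assume that $f_a$ is defined over a finite extension $F_a\subset\sN_a$ of $\sN$.

Choose distinct closed points of $\bP^1_\sN\times\{0\}$ with residue fields $F_a$, and let $\mathscr C$ be the blow-up of $\bP^1_\sN\times\bA^1_\sN$ at these points. The fibre $\mathscr C_0$ of $\mathscr C\to\bA^1_\sN$ is a comb. Map its handle to $p$ and its teeth to $X$ by the $f_a$. The resulting morphism $f$ satisfies $H^1(\mathscr C_0,f^*T_X)=0$. So the scheme of morphisms from the fibres of $\mathscr C$ to $X$ is smooth over $\bA^1_\sN$ at $[f]$.

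By Lemma~\ref{large}, this scheme has an $\sN$-point $f':\mathscr C_t\to X$ with $t\neq0$, as close to $[f]$ as we wish at the places of $\Sigma$. The point $\infty$ of the tooth indexed by $a$ is a smooth $\sN_a$-point of $\mathscr C_0$. Hence $\mathscr C_t$ has an $\sN_a$-point whose image by $f'$ is close to $p_a$. Weak approximation on $\mathscr C_t=\bP^1_\sN$ concludes the proof.
\end{proof}

\subsection{A curve of genus 1}
We end by showing that a variety over $\sN$ may have meromorphic points and none of bounded characteristic.

\begin{example}\label{genus1}
For $i\geq2$, put $z_i=1-2^{-i}$ and $z_i'=z_i+e^{-4^i}$. Let $B$ and $B'$ be the Blaschke products with zeros $(z_i)$ and $(z'_i)$. Let $X\subset\bP^3_\sN$ be the curve
$$Bx_1^2=x_0^2-x_3^2,\qquad B'x_2^2=x_0^2+x_3^2.$$
These equations have nonzero holomorphic solutions near each point of $\bD$. The local points of $X$ thus form a torsor under the sheaf of meromorphic points of its Jacobian. Up to a skyscraper sheaf, the exponential map presents the latter as a quotient of a line bundle by a constructible sheaf. Its first cohomology group on $\bD$ therefore vanishes, and $X$ has a point whose coordinates are meromorphic on $\bD$.

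Suppose that $X$ had a point with coordinates in $H^\infty$. The multivalued map $[x_0:\sqrt B\,x_1:\sqrt{B'}\,x_2:x_3]$ takes values in a fixed elliptic curve. Its monodromy along a circle that encloses only $z_i$ and $z'_i$ is an involution without fixed points. So the image of such a circle has length bounded below independently of $i$. By the length--area inequality, the image of the annulus $2e^{-4^i}<|z-z_i|<2^{-i-2}$ has area at least $c\,4^i$, for some $c>0$. The Riesz measure $\lambda$ of the subharmonic function
$$\log(|x_0|^2+|B||x_1|^2+|B'||x_2|^2+|x_3|^2)$$
then satisfies $\int(1-|z|)\,d\lambda=\infty$. This is impossible, as the function is bounded above.
\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[Ahl50]{Ahlfors} L.~V. Ahlfors, \emph{Open Riemann surfaces and extremal problems on compact subregions}, Comment. Math. Helv. \textbf{24} (1950).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

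\bibitem[Ber26]{Beraldo} D.~Beraldo, \emph{Forms over nonreal function fields}, arXiv:2612.04301.

\bibitem[BS92]{BS} S.~Bu and W.~Schachermayer, \emph{Approximation of Jensen measures by image measures under holomorphic functions and applications}, Trans. Amer. Math. Soc. \textbf{331} (1992).

\bibitem[BW21]{BW} O.~Benoist and O.~Wittenberg, \emph{The tight approximation property}, J. reine angew. Math. \textbf{776} (2021).

\bibitem[DGX26a]{DGXFano} Y.-H. Du, B.~Guo and S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem[DGX26b]{DGXOka} Y.-H. Du, B.~Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[DLS94]{DLS} J.-P. Demailly, L.~Lempert and B.~Shiffman, \emph{Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}, Duke Math. J. \textbf{76} (1994).

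\bibitem[Dri02]{Drinfeld} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[EGZ11]{EGZ} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Viscosity solutions to degenerate complex Monge--Amp\`ere equations}, Comm. Pure Appl. Math. \textbf{64} (2011).

\bibitem[Gar07]{Garnett} J.~B. Garnett, \emph{Bounded analytic functions}, Graduate Texts in Mathematics 236, Springer, 2007.

\bibitem[GHS03]{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[GK00]{GK} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Gou12]{Gournay} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Hel64]{Helson} H.~Helson, \emph{Lectures on invariant subspaces}, Academic Press, 1964.

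\bibitem[HT06]{HT} B.~Hassett and Y.~Tschinkel, \emph{Weak approximation over function fields}, Invent. math. \textbf{163} (2006).

\bibitem[HX09]{HX} A.~Hogadi and C.~Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem[Kol96]{KollarBook} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol99]{KollarLocal} J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. \textbf{150} (1999).

\bibitem[LM22]{LM} S.~Lyu and T.~Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

\bibitem[Mor79]{Mori} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).

\bibitem[Pol93]{Poletsky} E.~A. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. \textbf{42} (1993).

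\bibitem[Pop96]{Pop} F.~Pop, \emph{Embedding problems over large fields}, Ann. of Math. \textbf{144} (1996).

\bibitem[Voj87]{Vojta} P.~Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Mathematics 1239, Springer, 1987.

\bibitem[Wu26]{Wu} P.~Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\bibitem[Zha06]{Zhang} Q.~Zhang, \emph{Rational connectedness of log $\mathbf Q$-Fano varieties}, J. reine angew. Math. \textbf{590} (2006).

\end{thebibliography}
\end{document}
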